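# The existence of designs with almost polynomial bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the divisibility conditions suffice for the existence of a Steiner system $S(2,k,n)$ as soon as $n\ge k^{C}$, where $C$ is an absolute constant. For every fixed $t\ge3$, they suffice for $S(t,k,n)$ as soon as $n\ge k^{C_t\log\log k}$. The previous bounds were exponential in a power of $k$. Under the same bounds, simple $t$-designs exist for every admissible index $\lambda$.

## 1. Introduction

A $t$-$(n,k,\lambda)$ *design* is a family of distinct $k$-subsets of an $n$-set, called blocks, such that every $t$-set lies in exactly $\lambda$ blocks. For $\lambda=1$ it is a *Steiner system* $S(t,k,n)$. The parameters of a design must be *admissible*:
$$\binom{k-i}{t-i}\ \Big|\ \lambda\binom{n-i}{t-i}\qquad(0\le i\le t).$$

**Known results.** For fixed $t,k,\lambda$ and large $n$, admissibility is sufficient. This is due to Wilson [W2] for $t=2$ and to Keevash [K1] in general; other proofs are in [GKLO, DP, K3]. Chang [C] gave explicit bounds for Wilson's theorem. The best bound I know of for Steiner systems, even when $t=2$, is that of Keevash [K3]:
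$$n>(4k)^{90k(2k)^t\left(6\binom kt\right)^2}=\exp\big(\Theta_t(k^{3t+1}\log k)\big).$$

A second line of work allows $k$ to grow polynomially with $n$. In that range Kuperberg, Lovett and Peled [KLP] proved the existence of designs, and Lovett, Rao and Vardy [LRV] the existence of large sets of designs. Their method needs $\lambda$ to be at least a large power of $n$. Keevash [K2] later obtained large sets for all feasible $\lambda$, with $k$ fixed.

**New result.** We obtain every index, including $\lambda=1$, in a polynomial or almost polynomial range.

**Theorem 1.** *For every $t\ge2$ there is $C=C(t)$ with the following property. Let $k>t$ and*
$$n\ge k^{C}\quad\text{if }t=2,\qquad\qquad n\ge k^{C\log\log k}\quad\text{if }t\ge3.$$
*Then a $t$-$(n,k,\lambda)$ design exists for every admissible $\lambda$ with $1\le\lambda\le\binom{n-t}{k-t}$.*

By Fisher's inequality, a nontrivial $S(2,k,n)$ has $n\ge k^2-k+1$. So the least order of a nontrivial $S(2,k,n)$ is $k^{\Theta(1)}$. For general $k$, I know of no earlier subexponential upper bound on this order. I do not know whether the factor $\log\log k$ can be removed for $t\ge 3$, or whether large sets of Steiner systems exist in this range.

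**Method.** The nibble is unavailable here, because a random $t$-graph of density $1/2$ on so few vertices contains no $k$-clique. We use two new ingredients instead:

- an algebraic absorber of polynomial size, built from traces of matrices (Section 3);
- a packing that misses only a $k^{-b}$ fraction of the $t$-sets, for any fixed $b$ (Section 4). This is the only source of the factor $\log\log k$.

Several other ideas are borrowed. The scheme of a template, an integral solution and clique exchanges is Keevash's [K1, K3]. Nested vertex sets and covering by induction on links follow [GKLO]. Local decoding appears in [W1, KLP, K3]. Labelling edges by linear forms is in the spirit of the block-spreading constructions of Wilson and Blanchard [B]. We prove all the quantitative versions that we need.

Besides standard concentration inequalities and the spectrum of the Kneser graph, we use four published results. The last two are needed only for $\lambda>1$.

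- **(F1)** [I] For large $x$ there is a prime in $[x-x^{2/3},x]$.
- **(F2)** [GJ, W1] On at least $k+r$ vertices, every divisible integer vector on $r$-sets is an integer combination of $k$-cliques. (Divisibility is defined below.)
- **(F3)** [K2, Theorem 1.2] Fix $k>t\ge1$ and let $n$ be large. If $\lambda$ is admissible and divides $\binom{n-t}{k-t}$, then the $k$-sets can be partitioned into $t$-$(n,k,\lambda)$ designs.
- **(F4)** [KLP, Theorem 1.4] There is $c=c(t)$ such that a $t$-$(n,k,\lambda)$ design exists whenever the parameters are admissible and its number $\beta$ of blocks satisfies $\min(\beta,\binom nk-\beta)\ge n^{c}$.

## 2. Notation and the general theorem

Fix $d\ge2$. Throughout, $r\le d$ and $r<k\le\kappa$, where the integer $\kappa$ is large in terms of $d$ and all constants chosen. We write $x\lesssim y$ for $x\le\kappa^{O(1)}y$, with an exponent depending only on $d$. Put $\omega_r=1$ for $r\le2$ and $\omega_r=\log\log\kappa$ for $r\ge3$. *Edges* are $r$-sets, and $g+v$ means $g\cup\{v\}$.

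**Vectors.** For an integer vector $\Phi$ on $k$-sets, let $\partial\Phi(e)=\sum_{Q\supseteq e}\Phi(Q)$ for each edge $e$. An integer vector $L$ on edges is *divisible* if
$$\binom{k-|g|}{r-|g|}\ \Big|\ \sum_{e\supseteq g}L(e)\qquad\text{whenever }|g|\le r.$$
We identify $r$-graphs with their indicator vectors. Every $\partial\Phi$ is divisible. If $L$ is divisible, then so is its *link* $L_S(g)=L(S\cup g)$, with parameters $r-|S|$ and $k-|S|$.

Consider a signed family of sets, each of size at least $r$, in a ground set of size $n$. The *load* of a set $g$ is the number of members containing $g$, counted with absolute multiplicity. The *degree* of the family is the largest load of an $(r-1)$-set. The family is *$\theta$-sparse* if its degree is at most $\theta n$. In that case every $g$ with $|g|<r$ has load at most $\theta n^{r-|g|}$. If $\Phi$ is $\theta$-sparse, then $\partial\Phi$ is $k\theta$-sparse.

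**Complexes.** A *complex* on an $n$-set $V$ is a nonempty family of subsets of $V$, called *faces*, which is closed under taking subsets and whose minimal nonfaces have size at most $d$. Singletons may be nonfaces.

A vertex $v$ is *bad* for a face $g$ if $g+v$ is not a face. The complex is *$\varepsilon$-dense* if every face of size less than $d$ has at most $\varepsilon n$ bad vertices. A vertex is *generic* for $X\subseteq V$ if it lies outside $X$ and is bad for no face contained in $X$. In an $\varepsilon$-dense complex, the number of vertices that are not generic for $X$ is at most
$$|X|+(|X|+1)^d\varepsilon n.\tag{1}$$

**Theorem 2.** *For $0\le r\le d$ there is $C_r=C_r(d)$ with the following property. Let $\mathcal K$ be a $\kappa^{-C_r}$-dense complex on $n\ge\kappa^{C_r\omega_r}$ vertices whose $r$-faces form a divisible $r$-graph. Then some family of $k$-faces covers each $r$-face exactly once.*

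Here a $j$-face is a face with $j$ elements. Taking $\mathcal K$ to consist of all sets gives Theorem 1 for $\lambda=1$.

We will often use the following form of polynomial interpolation.

**(TD)** If $x_1,\dots,x_m\in\mathbb F_q$ are distinct, then the sets $\{(i,g(x_i)):i\in[m]\}$, for polynomials $g$ of degree less than $r$, decompose the complete $m$-partite $r$-graph on $[m]\times\mathbb F_q$.

In Sections 3–5 we assume $r\ge1$.

## 3. An algebraic absorber

Consider $m$-partite $r$-graphs on $[m]\times W$. For an $r$-set $I\subseteq[m]$, the edges of $G$ over $I$ form a set $G_I\subseteq W^I$. For $A\subseteq[m]$, an *$A$-clique* is a clique with one vertex in each part indexed by $A$.

Define the product $G\otimes G'$ on $[m]\times(W\times W')$ by $(G\otimes G')_I=G_I\times G'_I$. It distributes over edge-disjoint unions. The product of an $A$-clique and an $A'$-clique is an $(A\cap A')$-clique.

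Let $p\ge m$ be prime, and put $v_i=(1,i,\dots,i^{r-1})\in\mathbb F_p^r$ for $i\in[m]$. Any $r$ of these vectors form a basis. The *label* of an edge $(x_i)_{i\in I}$ on $[m]\times\mathbb F_p^r$ is the trace of the linear map sending $v_i$ to $x_i$ for all $i\in I$. Over each $I$, all labels are equally frequent.

Call a function $f(I)=a_0+\sum_{i\in I}a_i$ with integer coefficients *linear*. For linear $f,g$ with $0\le g-f\le p$, let $[f,g)$ be the $r$-graph whose edges over $I$ are those with label in $\{f(I),\dots,g(I)-1\}$ modulo $p$. Let $\chi_z(I)$ be the indicator of $z\in I$.

**Lemma 3.** *Let $A\subseteq[m]$.*

*(a) The restriction of $[f,f+1)$ to the parts in $A$ decomposes into $A$-cliques.*

*(b) Suppose that $g-f=\sum_{z\in A}w_z(1-\chi_z)$ on the $r$-subsets of $A$, with integers $w_z\ge0$. Then the restriction of $[f,g)$ to $A$ decomposes into cliques of size $|A|-1$.*

*Proof.* (a) Use the cliques $(Tv_i+a_iv_i)_{i\in A}$, where $T$ ranges over the matrices of trace $a_0$. An edge $(x_i)_{i\in I}$ determines a unique matrix $T$ with $Tv_i=x_i-a_iv_i$ for $i\in I$. Its label is $\operatorname{tr}T+\sum_{i\in I}a_i$, which equals $f(I)$ exactly when $\operatorname{tr}T=a_0$.

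(b) Go from $f$ to $g$ by adding one term $1-\chi_z$ at a time. Each intermediate function $f'$ is linear. On $A$, the graph $[f',f'+1-\chi_z)$ is the restriction of $[f',f'+1)$ to $A\setminus\{z\}$. Now apply (a). ∎

Note that
$$\sum_{z\in A}(1-\chi_z)=|A|-r\quad\text{on the $r$-subsets of }A.\tag{2}$$

Now set $K=k+r$ and $D=k(k-1)\cdots(k-r+1)$. Take $m=K$ and a prime $p\in(3d\kappa D,6d\kappa D]$. Let $\Lambda$ be the largest multiple of $D$ with $\Lambda+KD\le p$, so that $\Lambda\ge D$. Put
$$W=(\mathbb F_p^r)^r,\qquad s=|W|\lesssim1,\qquad P=[-KD,\Lambda)^{\otimes r}.$$
Let $H$ be the complete $K$-partite $r$-graph on $[K]\times W$, and let $F=H\setminus P$. Let $\Gamma$ be the restriction of $[0,D)^{\otimes r}$ to the first $k$ parts.

By Lemma 3(a), each of $P$, $F$ and $H$ decomposes into $K$-cliques. Also $\Gamma$ has a decomposition into $k$-cliques that includes the *zero clique* $[k]\times\{0\}$. The density of $F$ in $H$ is at most $rD/p\le1/\kappa$.

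**Lemma 4.** *The graph $P$ decomposes into $k$-cliques. So does $P\setminus\Gamma_I$, for every $r$-set $I\subseteq[k]$.*

*Proof.* Call a graph *reducible* if its restriction to each $A\subseteq[K]$ with $|A|>k$ decomposes into cliques of size $|A|-1$. A product of $r$ reducible graphs decomposes into $k$-cliques. Indeed, decompose the first factor, then decompose the second factor on the parts of each resulting clique, and so on.

If $k<|A|\le K$, then $|A|-r$ divides $D$. By (2) and Lemma 3(b), the graph $[f,g)$ is therefore reducible whenever
$$g-f=\alpha D+\beta D(1-\chi_u)$$
with integers $\alpha,\beta$ such that either $\alpha\ge0$ and $\beta\in\{0,1\}$, or $\alpha\ge K$ and $\beta=-1$. (If $u\notin A$, then $1-\chi_u=1$ on $A$.) In particular $P$ decomposes.

Let $I=\{u_1,\dots,u_r\}$. Split the $j$th factor of $P$ into
$$X_j^-=[-KD,0),\qquad X_j^0=[0,D\chi_{u_j}),\qquad X_j^+=[D\chi_{u_j},\Lambda).$$
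By the criterion above, the four graphs $X_j^\pm$ and $X_j^\pm\cup X_j^0$ are reducible. The product $\bigotimes_jX_j^0$ has edges only over $I$, and it equals $\Gamma_I$. So it suffices to partition $\{-,0,+\}^r\setminus\{0\}$ into product sets whose factors have the form $\{\pm\}$ or $\{0,\pm\}$.

For $y\in\{-,+\}^r$ put $y_0=-y_r$. Let $B_y$ be the product set whose $j$th factor is $\{0,y_j\}$ if $y_j=y_{j-1}$, and $\{y_j\}$ otherwise. Then $x\in B_y$ exactly when
$$y_j=x_j\ \text{ for all $j$ with }x_j\ne0,\qquad y_j=y_{j-1}\ \text{ for all $j$ with }x_j=0.$$
For $x\ne0$ these equations have a unique solution $y$, found by going around cyclically from a nonzero coordinate. For $x=0$ they have none. So the sets $B_y$ form the required partition. ∎

Let $P[s]$ be the blow-up of $P$ in which each vertex is replaced by a *cluster* of $s$ vertices.

**Lemma 5.** *The graph $P[s]$ decomposes into $k$-cliques. Moreover, let $e$ be any edge of $P$, and place a copy of some $\Gamma_I$ on the clusters of $e$, using arbitrary bijections from its $r$ parts to those $r$ clusters. Then $P[s]$ minus this copy also decomposes into $k$-cliques.*

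*Proof.* We have $P[s]\cong P\otimes H$, and permuting the vertices within a cluster is an automorphism. Since $H$ decomposes into $K$-cliques, $P\otimes H$ is an edge-disjoint union of copies of $P$. This proves the first claim.

For the second, permute the parts of $H=P\cup F$ to obtain $H=P'\cup F'$, so that $I$ is sent to the parts of $e$ in the prescribed order. Then $P\otimes F'$ is an edge-disjoint union of copies of $P$. Also $P\otimes P'$ is an edge-disjoint union of copies of $P'$, one for each $K$-clique in a decomposition of $P$. After permuting within clusters, the given graph is the distinguished $\Gamma_I$ in the copy of $P'$ belonging to the clique through $e$. Apply Lemma 4 to every copy. ∎

## 4. Almost perfect packings

**Proposition 6.** *For every fixed integer $b\ge1$ there is $N$ with*
$$\max(\kappa^b,2Ks)\le N\le\kappa^{O_{b,d}(\omega_r)}$$
*such that edge-disjoint copies of $P$ cover all but a $\kappa^{-b}$ fraction of the complete $r$-graph on $N$ vertices.*

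Throughout this section $a=\kappa^{b+2}$.

**Lemma 7.** *Let $m\le a$ be large in terms of $r$, and let $(\log m)^4\le\mu\le m$. There are a prime power $q\in[a^3,2a^4]$, distinct $x_1,\dots,x_m\in\mathbb F_q$, and sets $R_i\subseteq\mathbb F_q$ of size $\lceil\mu q/m\rceil$ such that every polynomial $g$ of degree less than $r$ satisfies*
$$\big|\#\{i:g(x_i)\in R_i\}-\mu\big|\le\mu^{2/3}.$$

*Proof.* Take a power of two $q_0\in[m,2m)$ and distinct $x_i\in\mathbb F_{q_0}$. For each $i$ independently, order $\mathbb F_{q_0}$ at random. Let $R_i^-\subseteq R_i^+$ be the initial segments of sizes $\lfloor\mu q_0/m\rfloor$ and $\lceil\mu q_0/m\rceil$.

For a fixed polynomial over $\mathbb F_{q_0}$, each count $\#\{i:g(x_i)\in R_i^\pm\}$ is binomial with mean within $1$ of $\mu$. By Chernoff's bound, it differs from $\mu$ by more than $\mu^{2/3}$ with probability at most $2\exp(-\mu^{1/3}/4)$. There are at most $2(2m)^r$ such counts, so for some choice none of them deviates this much.

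Let $q$ be the least power of $q_0$ with $q\ge a^3$. Let $\pi:\mathbb F_q\to\mathbb F_{q_0}$ be an $\mathbb F_{q_0}$-linear surjection. Choose $R_i$ of the required size with $\pi^{-1}(R_i^-)\subseteq R_i\subseteq\pi^{-1}(R_i^+)$. The lemma follows because $\pi(g(x_i))=(\pi g)(x_i)$, where $\pi$ acts on coefficients. ∎

*Proof of Proposition 6.* We first solve a continuous problem. A *box* is a family of disjoint half-open intervals in $[0,1)$, and its *order* is the number of intervals. Its *region* is the set of points of $[0,1)^r$ whose coordinates lie in $r$ distinct intervals of the box. A box is *balanced* if its intervals have a common length, called its *width*.

**Claim.** There are balanced boxes of order $K$ and width at least $\kappa^{-O_{b,d}(\omega_r)}$ whose regions are disjoint and have total measure $1-O(1/a)$.

For $r=1$, cut $[0,1)$ into $K$ equal intervals. For $r=2$, do the same, and repeat inside every interval until the lengths are at most $1/a$. Each subdivision gives one box.

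Now let $r\ge3$. Our basic operation is a *split*. Cut each interval of a box into cells indexed by $\mathbb F_q$, possibly unequal or empty, and assign distinct evaluation points to the intervals. By (TD), the region is partitioned into the regions of $q^r$ boxes, each taking one cell from each interval.

Start with $a$ equal intervals. Their region has measure $1-O(1/a)$. We reduce the order in rounds.

*One round.* Consider a balanced box of order $K+j\le a$, where $j$ exceeds a large constant $j_0(r)$. We replace it by balanced boxes whose orders lie in $[K,K+j^{3/4}]$.

Put $\Delta_0=j-\frac12j^{3/4}$. During the round, every box has $K+j$ intervals and parameters $m,\Delta,w$. It has $m$ *marked* intervals of length $(1-\Delta/m)w$, and its other intervals have length $w$. Initially all intervals are marked and $\Delta=\Delta_0$, which determines $w$.

In each step we apply Lemma 7 to the marked intervals. We give the unmarked intervals further distinct evaluation points and cut them into $q$ equal unmarked cells. There are two cases.

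*Case A: $(\log m)^4>\Delta_0/2$.* Use $\mu=4(\log m)^4$, so that $2\Delta_0<\mu\le m$. Put $\rho=|R_i|/q$, so that $\mu\le\rho m\le\mu+1$. In the $i$th marked interval, mark the cells indexed by $R_i$ and give them length $(1-\Delta/(\rho m))w/q$. Give the other cells length $w/q$. These lengths sum to $(1-\Delta/m)w$, as required. After the split, every box has parameters
$$w'=w/q,\qquad m'=\mu\pm\mu^{2/3},\qquad \Delta'=\frac{\Delta m'}{\rho m}=(1\pm2\mu^{-1/3})\Delta.$$
We continue the round in each of these boxes.

Successive values of $\mu$ in Case A satisfy $\mu'\le4(\log2\mu)^4\le\sqrt\mu$, and all exceed $2\Delta_0$. Hence Case A occurs $O(\log\log\log a)$ times in succession, and throughout the round
$$\Delta=\Delta_0\pm O(\Delta_0^{2/3}).$$
In particular $\Delta/(\rho m)\le3/4$. So every marked interval has length at least $w/a$, as is also true initially.

*Case B: $(\log m)^4\le\Delta_0/2$.* Use $\mu=\Delta$. In the $i$th marked interval, make the cells indexed by $R_i$ empty and give the others length $w/q$. Discard the remainder of the interval, which has length at most $w/q$. This loses at most an $ra^{-2}$ fraction of the region. After the split, all boxes are balanced and have order
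$$K+j-\Delta\pm\Delta^{2/3}=K+\tfrac12j^{3/4}\pm O(j^{2/3})\in[K,K+j^{3/4}].$$
This ends the round.

*Counting splits.* After $O(\log\log a)$ rounds, all orders lie in $[K,K+j_0]$. Case A occurs only in rounds with $j=O((\log a)^4)$, and there are $O(\log\log\log a)$ such rounds. So each final box is obtained by
$$O\big(\log\log a+(\log\log\log a)^2\big)=O(\log\log a)$$
splits. Its width is therefore at least $a^{-O(\log\log a)}$.

*Reaching order $K$.* Suppose a balanced box has order $m$ with $K<m\le K+j_0$. Take a prime $p'\in[a^3,2a^3]$ and cut each interval into equal cells indexed by $\mathbb F_{p'}^r$. Let $\Lambda'$ be the largest multiple of $m-r$ that is at most $p'$. By (2) and Lemma 3(b), the graph $[0,\Lambda')$ decomposes into cliques of size $m-1$. This gives balanced boxes of order $m-1$ and loses at most an $a^{-2}$ fraction of the region. At most $j_0$ repetitions prove the Claim.

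*Discretization.* Let $w_0$ be the least width, and take $N_0=\lceil a^4/w_0\rceil$ equally spaced points in $[0,1)$. For a box of width $w$, (F1) gives a prime $q$ with $(1-1/a)wN_0\le q\le wN_0-1$. Choose $q$ points in each interval of the box and apply (TD). Together, the boxes give edge-disjoint $K$-cliques covering a $1-O(1/a)$ fraction of the $r$-sets of the $N_0$ points.

Replace each point by $s^{b+2}$ vertices, so that $N=N_0s^{b+2}$. Each clique becomes a copy of
$$H^{\otimes(b+2)}=F^{\otimes(b+2)}\ \sqcup\ \bigsqcup_{i=1}^{b+2}F^{\otimes(i-1)}\otimes P\otimes H^{\otimes(b+2-i)}.$$
The first term has density at most $1/a$. Every other term is an edge-disjoint union of copies of $P$, since $F$ and $H$ decompose into $K$-cliques. The uncovered fraction is $O(1/a)\le\kappa^{-b}$. ∎

## 5. Sparse integral decompositions

### Random extensions

Consider a list of *tasks* in a large ground set of size $n$. Each task has one or two *roots*, which are sets of size at least $r$. Let $X_j$ be the union of the roots of task $j$.

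We process the tasks in order, enlarging $X_j$ to a set $Y_j$ of size at most $h$, where $h\ge2$. The *new* vertices are added one at a time. Each is chosen uniformly from a set of at least $n/h$ vertices that may depend on the past. The process may be stopped early. An edge $e\subseteq Y_j$ is *fresh* for task $j$ if it contains a new vertex and $e\cap X_j$ lies in a root of that task.

**Lemma 8.** *Suppose the family of all roots is $\theta$-sparse, with $\theta\ge n^{-1/2}$. Let $E$ be a fixed set of edges. With probability at least $1-e^{-\sqrt n}$, the number of pairs $(j,e)$ with $e\in E$ fresh for task $j$ is at most*
$$2(2h^2)^r\theta|E|+h^r\sqrt n.$$
*If every task has one root, then with probability at least $1-n^re^{-\sqrt n}$ the family $(Y_j)$ is $h^{O(1)}\theta$-sparse.*

*Proof.* Given the history before task $j$, the probability that $e\subseteq Y_j$ is at most $(h^2/n)^{|e\setminus X_j|}$. Summing this over the tasks for which $e$ could be fresh gives at most
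$$\sum_{g\subsetneq e}\theta n^{r-|g|}(h^2/n)^{r-|g|}\le(2h^2)^r\theta.$$
So the number $\xi_j\le h^r$ of edges of $E$ fresh for task $j$ has conditional mean at most a deterministic $\mu_j$, where $\sum_j\mu_j\le(2h^2)^r\theta|E|$. Since $e^x\le1+2x$ on $[0,1]$,
$$\mathbb E\exp\Big(h^{-r}\sum_j\xi_j\Big)\le\exp\Big(2h^{-r}\sum_j\mu_j\Big).$$
Markov's inequality gives the first assertion.

For the second, apply the first to the edges containing each $(r-1)$-set $f$. If $f\subseteq Y_j$, then either $f\subseteq X_j$ or $f$ lies in an edge fresh for task $j$. ∎

### Reduction modulo $M$

Put $M=\prod_{i=0}^r\binom{k-i}{r-i}$, so that $M\lesssim1$.

**Lemma 9.** *Consider a $\kappa^{-d-1}$-dense complex on $n\ge\kappa^2$ vertices. Let $L$ be a $\theta$-sparse vector on its $r$-faces, with $\theta\ge n^{-1/2}$ and all entries divisible by $M$. Then $L=\partial\Phi$ for a $\kappa^{O(1)}\theta$-sparse vector $\Phi$ on $k$-faces.*

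*Proof.* On a $(k+r)$-set, index the $k$-subsets by their complements. Then $\partial$ is the adjacency matrix $A$ of a Kneser graph, whose eigenvalues are $(-1)^i\binom{k-i}{r-i}$ for $0\le i\le r$. Hence
$$\prod_{i=0}^r\Big(A-(-1)^i\tbinom{k-i}{r-i}\,\mathrm{Id}\Big)=0.$$
Expanding gives $AB=M\cdot\mathrm{Id}$ for an integer matrix $B$ whose entries have absolute value $\lesssim1$. So $M$ times any edge of a $(k+r)$-set is the boundary of $\lesssim1$ signed $k$-subsets.

Take $|L(e)|/M$ copies of each edge $e$. By (1) and Lemma 8, they can be extended by generic vertices to a $\kappa^{O(1)}\theta$-sparse family of $(k+r)$-faces. Apply the identity above in each face, with the sign of $L(e)$. ∎

### The integral solution

**Proposition 10.** *There are $C,c>0$, depending only on $d$, with the following property. Let $\mathcal K$ be a $\kappa^{-C}$-dense complex on $n\ge\kappa^C$ vertices. Let $L$ be a divisible $\theta$-sparse vector on its $r$-faces, with $\theta\ge n^{-1/2}$. Then $L=\partial\Phi$ for a $\kappa^C\max(\theta,\theta^c)$-sparse vector $\Phi$ on $k$-faces.*

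*Proof.* We use induction on $r$. Say that $U'\subseteq U$ is *$\varepsilon$-good for $U$* if every face $g\subseteq U$ with $|g|<d$ has at most $\varepsilon|U'|$ bad vertices in $U'$.

**Pushing claim.** There are constants $C'\ge d+2$, $A\ge1$ and $0<c'\le1$ such that the following holds. Let $U'$ be $\kappa^{-C'}$-good for $U$, with $|U|=u$ and $|U'|=\mu u\ge\kappa^{C'}$. Let $L$ be a divisible vector on faces in $U$ that is $\theta$-sparse in $U$, where $\theta\ge u^{-1/2}$. Then there is a vector $\Phi$ on $k$-faces in $U$, of degree $\lesssim\mu^{-A}\max(\theta,\theta^{c'})u$, such that $L-\partial\Phi$ is supported in $U'$.

*Proof of the claim.* In rounds $i=r,r-1,\dots,1$ we eliminate the edges with $i$ vertices outside $U'$. Bounds of the stated form are preserved under a bounded number of compositions. So it suffices to treat one round, writing $L$ and $\theta$ for the current vector and its sparsity.

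In round $r$, extend each signed copy of an edge disjoint from $U'$ to a $k$-face, using generic vertices of $U'$. Lemma 8 applies with $h=\max(k,2/\mu)$. This also settles the claim for $r=1$.

Now let $i<r$ and $r'=r-i$. For each $i$-set $S\subseteq U\setminus U'$, the link $L_S$ is divisible, supported in $U'$, and $(\theta/\mu)$-sparse in $U'$. We process the sets $S$ with $L_S\ne0$ one at a time. For each we find a vector $\Phi_S$ on $(k-i)$-subsets $Q\subseteq U'$ with $S\cup Q\in\mathcal K$, such that $\partial\Phi_S=L_S$. Subtracting the boundaries of the corresponding signed blocks $S\cup Q$ removes all edges through $S$. Every other edge it affects has fewer than $i$ vertices outside $U'$.

Each $\Phi_S$ will be $\sigma$-sparse in $U'$, where
$$\sigma=\kappa^{O(1)}\mu^{-1}\max(\theta,\theta^{c_0})\ge\theta$$
and the constants come from the induction hypothesis. Put $\delta=\mu\kappa^{-C'}$ and $\tau_j=2\sigma\delta^{-j}$. Call a set $g$ with $|g|<r$ *heavy* if its load, among the blocks from previously processed sets $S$ in this round, is at least $\tau_{|g|}u^{r-|g|}$. We will obey the following rule.

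> A block $S\cup Q$ may contain a heavy set $g$ only if it is the single block assigned to a copy of an edge $e$ of $L_S$, and $g\subseteq S\cup e$.

We first derive the consequences of this rule. If $|g\cap U'|<r'$, then summing over $S\supseteq g\setminus U'$ bounds the load of $g$ by $\sigma u^{r-|g|}$. So such a set is never heavy.

Otherwise, a single $S$ adds at most $\sigma u$ to the load of $g$. Once $g$ is heavy, the rule allows a further load of at most its load in $L$, which is at most $\theta u^{r-|g|}$. Hence at all times
$$\operatorname{load}(g)\le2\tau_{|g|}u^{r-|g|}\qquad(|g|<r).\tag{3}$$
By double counting, each $g$ has at most $2k\delta u=2k\kappa^{-C'}|U'|$ vertices $v\notin g$ with $g+v$ heavy.

We now construct $\Phi_S$. Let $\mathcal L$ be the complex of sets $g\subseteq U'$ such that $S\cup g$ is a face containing no heavy set. It is $4^d(2k+1)\kappa^{-C'}$-dense.

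Extend each signed copy of an edge $e$ of $L_S$ to a $(k-i)$-set $Q\subseteq U'$. Choose each new vertex to be generic for the current set together with $S$, and so that it completes no heavy set. If $C'$ is large, at least half of $U'$ is available. By Lemma 8 we can make these sets $\kappa^{O(1)}\theta/\mu$-sparse in $U'$.

Every heavy subset of $S\cup Q$ lies in $S\cup e$ and has at least $r'$ vertices in $U'$, so it contains $e$. Thus all $r'$-subsets of $Q$ other than $e$ belong to $\mathcal L$. After subtracting the boundaries of the signed sets $Q$, the remainder of $L_S$ is therefore supported on $\mathcal L$. If $C'$ is large, the induction hypothesis expresses it as a boundary in $\mathcal L$.

This gives a $\sigma$-sparse $\Phi_S$ obeying the rule. Finally, (3) with $|g|=r-1$ bounds the degree of the round, proving the claim.

*Nested sets.* Put $c=c'/(A+1)$, $\mu=\min(1,\theta^c)$ and $u_0=\kappa^{3C'+3}$. Take $C$ large. Choose sets
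$$V=U_0\supseteq U_1\supseteq\dots\supseteq U_m$$
with $|U_1|=\lceil\mu n\rceil\ge n^{3/4}$, with $|U_{\ell+1}|=\lceil|U_\ell|/2\rceil$ for $\ell\ge1$, and with $u_0\le|U_m|\le2u_0$.

Choose each set at random inside the previous one. By Hoeffding's inequality and a union bound, we can ensure that for each face in $U_\ell$ of size less than $d$, the proportion of bad vertices in $U_{\ell+1}$ exceeds that in $U_\ell$ by at most $|U_{\ell+1}|^{-1/3}$. These errors sum to $O(u_0^{-1/3})$. So each $U_{\ell+1}$ is $\kappa^{-C'}$-good for $U_\ell$.

Put $B=\max(\theta,\theta^c)$, and call the degree of the blocks used in an operation its *cost*. If $\theta<1$, push $L$ into $U_1$, at cost $\lesssim\mu^{-A}\theta^{c'}n=Bn$. If $\theta\ge1$, then $U_1=V$ already.

For $\ell=1,\dots,m$, do the following. First use Lemma 9 in $U_\ell$ to replace each entry by its remainder modulo $M$, keeping its sign. The vector is now $M$-sparse in $U_\ell$. Then, if $\ell<m$, push it into $U_{\ell+1}$, at cost $\lesssim|U_\ell|$. The first reduction costs $\lesssim Bn$, and the reduction in $U_\ell$ for $\ell\ge2$ costs $\lesssim|U_{\ell-1}|$. The total cost is $\lesssim Bn+\sum_{\ell\ge1}|U_\ell|\lesssim Bn$.

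*The last set.* By (1), we can choose a set $Z$ of $u_0$ vertices, each generic for $U_m$ together with the earlier vertices of $Z$. Then $Z$ is a face, and it is $0$-good for $U_m\cup Z$. Push the vector into $Z$. This costs $\lesssim1$ and leaves a divisible vector $L'$ of total weight $\lesssim1$.

By (F2), $L'$ is an integer combination of cliques in $Z$. Modulo $M$, these cliques generate a group of order at most $M^{|Z|^r}$, so at most $|Z|^r\log_2M$ of them already generate it. Thus $L'\equiv\partial\Phi'\pmod M$ for some $\Phi'$ in $Z$ of total weight $\lesssim1$. Apply Lemma 9 in $Z$ to $L'-\partial\Phi'$, at cost $\lesssim 1$. ∎

## 6. Proof of Theorem 2

For $r=0$ we need only one $k$-face, which exists by (1). Let $r\ge1$ and assume the theorem for smaller $r$. Put
$$\delta=\kappa^{-2-\max_{i<r}C_i},\qquad\eta=\kappa^{-b},$$
where $b$ is a large constant. All exponents implicit in $\lesssim$ and $\kappa^{O(1)}$ below are independent of $b$.

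Take $N$ and a packing from Proposition 6. Then choose $C_r$ so large that $n\ge(Ns/\eta)^{10}$, that $\kappa^{-C_r}\le\eta/s^d$, and that the earlier lower bounds on $n$ hold.

By (F1) there is a prime $q$ with $(1-\eta)n\le Nqs\le n$. Arrange $Nqs$ of the vertices into $N$ *columns*, each consisting of $q$ *clusters* of size $s$.

For a complex $\mathcal H$, define $\mathcal H^\circ\subseteq\mathcal H$ as follows. Its faces are the sets whose vertices lie in distinct columns and which remain in $\mathcal H$ when any of their vertices are replaced by others from the same clusters. This is a complex. If $\mathcal H$ is $\varepsilon$-dense, then $\mathcal H^\circ$ is $(d\eta+s^d\varepsilon)$-dense. In particular $\mathcal K^\circ$ is $\eta'$-dense, where $\eta'=(d+1)\eta$.

### Step 1: Covering the edges outside $\mathcal K^\circ$

Let $S_1,\dots,S_m$ be the minimal nonfaces of $\mathcal K^\circ$ that have size at most $r$ and belong to $\mathcal K$. At time $j$ we cover all still uncovered $r$-faces of $\mathcal K$ through $S_j$, using $k$-faces that contain $S_j$. All chosen blocks will be edge-disjoint.

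At time $j$, call a set *live* if it contains none of $S_1,\dots,S_{j-1}$. Put $\tau_i=\kappa\eta\delta^{-i}$. Call a set $g$ with $|g|<r$ *heavy* if its load among the earlier blocks is at least $\tau_{|g|}n^{r-|g|}$. We require that the blocks chosen at time $j$ contain no heavy $g$ with $|g\cup S_j|>r$.

This requirement implies that every live $g$ with $|g|<r$ satisfies
$$\operatorname{load}(g)\le3\tau_{|g|}n^{r-|g|}.\tag{4}$$
To see this, consider an earlier time $i$. If $|g\cup S_i|>r$, it contributes at most one block through $g$, and none once $g$ is heavy. These times contribute at most $\tau_{|g|}n^{r-|g|}+1$ in total.

If $|g\cup S_i|\le r$, it contributes at most $n^{r-|g|-\ell}$ blocks, where $\ell=|S_i\setminus g|\ge1$. Given $\ell$ and $S_i\cap g$, there are at most $\eta'n^\ell$ choices of $S_i$, since each vertex of $S_i$ is bad in $\mathcal K^\circ$ for the rest of $S_i$. These times contribute at most $r2^r\eta'n^{r-|g|}$ in total. This proves (4).

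Now consider time $j$, and write $S=S_j$. If $S$ is an edge that is already covered, do nothing. Otherwise let $\mathcal L$ be the complex on $V$ of all $g\subseteq V\setminus S$ such that:

- $S\cup g$ is a live face of $\mathcal K$;
- $S\cup g$ contains no covered edge;
- $S\cup g$ contains no heavy set $g'$ with $|g'\cup S|>r$.

The $(r-|S|)$-faces of $\mathcal L$ form exactly the link of $S$ in the graph of uncovered edges. So they form a divisible graph.

Let $g\in\mathcal L$ with $|g|<d$, and let $v\notin S$ be bad for $g$. Then one of the following holds for one of the at most $4^d$ sets $f\subseteq S\cup g$, all of which are live.

| Reason | Number of such $v$ is at most |
|---|---|
| $f$ has size less than $d$ and $v$ is bad for $f$ in $\mathcal K$ | $\kappa^{-C_r}n$ |
| $f+v$ is some $S_i$ | $\eta'n$ |
| $f+v$ is a covered edge | $3k\tau_{r-1}n$ |
| $f+v$ is heavy | $3k\delta n$ |

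The last two bounds follow from (4). So $\mathcal L$ is $\kappa^{-C_{r-|S|}}$-dense when $b$ is large. By induction its $(r-|S|)$-faces decompose into $(k-|S|)$-faces. Adding $S$ to each of these gives the required blocks.

After time $m$, let $\mathcal G$ consist of the faces of $\mathcal K^\circ$ that contain no covered edge. Its $r$-faces form the graph $G$ of all uncovered edges, which is divisible. By (4), both $\mathcal G$ and $\mathcal G^\circ$ are $\kappa^{O(1)}\eta$-dense. Moreover,
$$\mathcal G\text{ and }\mathcal G^\circ\text{ have the same faces of size less than }r,\tag{5}$$
namely those of $\mathcal K^\circ$. It remains to decompose $G$ into $k$-faces of $\mathcal G$.

### Step 2: The template

The faces of $\mathcal G^\circ$ define a $\kappa^{O(1)}\eta$-dense complex $\mathcal C$ on the $Nq$ clusters. In each column, label the clusters by $\mathbb F_q$, uniformly at random and independently of the other columns. By (TD) we obtain $q^r$ *sections*, each containing one cluster from every column. Any $r$ clusters in distinct columns lie in exactly one section.

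Place the packing from Proposition 6 on each section, using independent uniformly random bijections. Keep those copies of $P$ whose vertex sets are faces of $\mathcal C$. Each kept copy blows up to a copy of $P[s]$, which we call a *piece*. The pieces are edge-disjoint. Let $G^*$ be their union. All edges and cliques of a piece are faces of $\mathcal G^\circ$.

We claim that for some outcome,
$$\text{each $(r-1)$-face $f$ of $\mathcal G$ has $\lesssim\eta n$ vertices $v$ with }f+v\notin G^*.\tag{6}$$

By (5), the clusters of $f$ form a face $\bar f$ of $\mathcal C$. Its columns contain at most $r\eta n$ vertices. Condition on the labellings of these columns. Let $\xi$ be the number of clusters $z$ in the other columns for which $\bar f+z$ is not an edge of a kept copy.

Fix one of the $q$ sections through $\bar f$, and let $z$ be its cluster in a uniformly random other column. The preimage of $\bar f+z$ in the packing is a uniformly random ordered $r$-set. So it is uncovered with probability at most $\eta$.

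Condition on a covered preimage, and expose one at a time the clusters outside $\bar f$ of the corresponding copy of $P$. Each is uniform among the clusters in the unused columns, of which there are at least $Nq/2$. By (1), the copy fails to be a face with probability $\lesssim\eta$. Hence $\mathbb E\xi\lesssim\eta Nq$.

The variable $\xi$ depends on at most $N$ random permutations of $q$ elements and on $q$ independent placements. Transposing two labels, or changing one placement, affects at most two sections through $\bar f$. So it changes $\xi$ by at most $2N$. Expose the labels and the placements one at a time. Azuma's inequality gives
$$\mathbb P(\xi>\mathbb E\xi+\eta Nq)\le\exp(-\Omega(\eta^2q/N))\le e^{-\sqrt n}.$$
A union bound proves (6). Fix such an outcome.

By Lemma 5, $G^*$ is divisible. So $L=G\setminus G^*$ is divisible, and by (6) it is $\kappa^{O(1)}\eta$-sparse. Proposition 10 gives $L=\partial\Phi$ for a $\theta$-sparse vector $\Phi$ on $k$-faces of $\mathcal G$, where $\eta\le\theta\lesssim\eta^c$. By choosing $b$ large, we can make $\theta$ smaller than any prescribed negative power of $\kappa$.

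### Step 3: Separating the negative blocks

We replace $\Phi$ by a signed list $\Phi'$ of $k$-faces of $\mathcal G$ with $\partial\Phi'=L$ and the following property.

> $(*)$ Every negative block belongs to $\mathcal G^\circ$. The edges of the negative blocks, listed with multiplicity, lie in $G^*$ and in pairwise distinct pieces.

Take a prime $p_0\in[k,2k]$. Let $\Omega$ be the complete $k$-partite $r$-graph on $[k]\times\mathbb F_{p_0}$. It has two decompositions: $\Upsilon^0$, given by the polynomials of degree less than $r$, and $\Upsilon^1$, given by the monic polynomials of degree $r$. A block of $\Upsilon^0$ and a block of $\Upsilon^1$ share at most $r$ vertices. The blocks $B^0$ and $B^1$ given by $0$ and $(x-1)\cdots(x-r)$ share exactly $r$.

*Stage 1.* Each signed copy $\pm Q$ in $\Phi$ is a task with root $Q$. Embed $\Omega$ with $B^0$ mapped to $Q$ and all other vertices new. Replace $\pm Q$ by
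$$\pm\big(\Upsilon^1-(\Upsilon^0\setminus\{Q\})\big).$$
This preserves the boundary.

For each edge $e\subseteq Q$, exactly one of the replacement blocks contains $e$. It meets $Q$ exactly in $e$ and has the sign of $Q$. Call it a *near block at $e$*. All other replacement blocks meet $Q$ in fewer than $r$ vertices.

Since $\partial\Phi(e)=L(e)\ge0$, we can pair each negative near block at $e$ with its own positive near block at $e$.

*Stage 2.* Each such pair $(Q^+,Q^-)$ is a task with these two roots. Rule (R4) below ensures that $Q^+\cap Q^-=e$. Extend $e$ by new vertices to a $k$-set $Q^0$. Embed a copy $\Omega_1$ of $\Omega$ with $(B^0,B^1)$ mapped to $(Q^+,Q^0)$. Embed a copy $\Omega_2$ with $(B^0,B^1)$ mapped to $(Q^0,Q^-)$. All remaining vertices are new and distinct. Replace $Q^+-Q^-$ by
$$(\Upsilon_1^1\setminus\{Q^0\})+(\Upsilon_2^1\setminus\{Q^-\})-(\Upsilon_1^0\setminus\{Q^+\})-(\Upsilon_2^0\setminus\{Q^0\}).$$
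This also preserves the boundary.

The new negative blocks cover the edges of $\Omega_1$ outside $Q^+$ and the edges of $\Omega_2$ outside $Q^0$. They cover each only once, because $\Omega_1$ and $\Omega_2$ meet exactly in $Q^0$. Each such edge is either fresh for this task or an edge of $Q^-$ other than $e$.

*Choosing the vertices.* Let $X$ be the current vertex set of the current task. Choose the next vertex $v$ uniformly subject to the following rules.

- **(R1)** The vertex $v$ is generic for $X$ in both $\mathcal G$ and $\mathcal G^\circ$.
- **(R2)** Every edge made fresh by adding $v$ lies in a piece that contains no earlier fresh edge from either stage.
- **(R3)** The cluster of $v$ lies in no section containing $r$ clusters that meet $X$.
- **(R4)** In Stage 1, the cluster of $v$ is disjoint from the vertex set of every earlier task whose root shares an edge with the current root.

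Stop if fewer than $n/2$ vertices are available. Every task has $\lesssim1$ vertices. So (R1) excludes $\lesssim\eta n$ vertices, (R3) excludes $\lesssim N\le\eta n$, and (R4) excludes $\lesssim\theta n$.

For (R2), consider a prospective fresh edge $f+v$. By (R1), $f$ is a face of $\mathcal G$, so (6) applies to it. Let $E_f$ be the union of the pieces that have an edge containing $f$. Then $|E_f|\lesssim n$.

By Lemma 8, with positive probability every $E_f$ receives $\lesssim\theta n$ fresh edges in Stage 1, and the near blocks form a $\kappa^{O(1)}\theta$-sparse family. Each piece has $\lesssim1$ vertices, so on this event (R2) always excludes $\lesssim\theta n$ vertices. For large $b$, Stage 1 therefore does not stop early. Fix such an outcome. The roots of Stage 2 are then $\kappa^{O(1)}\theta$-sparse, and the same argument shows that Stage 2 can be completed.

*Verification of $(*)$.* By (R1) and (R4), the vertices of each task lie in distinct clusters. Suppose two edges $f+v$ and $f'+v$, made fresh at the same moment, lay in one piece. Then the section of that piece would contain the cluster of $v$ and at least $r$ clusters meeting $X$, contrary to (R3). Together with (R2), this shows that all fresh edges of all tasks lie in distinct pieces.

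Every negative near block has been removed. By the descriptions of the two stages, the final negative blocks cover only fresh edges, each at most once. This proves the second part of $(*)$.

The old vertices of each new block lie in a single root. So by (R1), every block is a face of $\mathcal G$. The old vertices of a final negative block either number fewer than $r$, or form an edge of some $Q^-$ that was fresh in Stage 1. They form a face of $\mathcal G^\circ$, by (5) in the first case and by (R2) in the second. By (R1), the whole block belongs to $\mathcal G^\circ$. This proves $(*)$.

### Step 4: Absorption

For each negative block $Q$ of $\Phi'$, place a copy $\Gamma^Q$ of $\Gamma$ on the $k$ clusters of $Q$, with $Q$ as its zero clique. Since $Q\in\mathcal G^\circ$, the graph $\Gamma^Q$ decomposes into $k$-faces of $\mathcal G$, one of which is $Q$.

For each edge $e\subseteq Q$, the part of $\Gamma^Q$ on the clusters of $e$ is a copy of some $\Gamma_I$ inside the piece containing $e$. By $(*)$, each piece receives at most one such copy. By Lemma 5, the rest of every piece decomposes into $k$-cliques, and these are faces of $\mathcal G$.

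So $G^*$ has a decomposition into $k$-faces that includes all negative blocks of $\Phi'$. Remove these blocks and add the positive blocks of $\Phi'$. The result is a family of $k$-faces with nonnegative multiplicities and boundary $G^*+L=G$. It is therefore a decomposition of $G$. Together with the blocks from Step 1, this proves Theorem 2. ∎

## 7. Proof of Theorem 1

Put $r=t$ and $d=t+1$. The admissible indices are the multiples of a least positive one, $\lambda_0$. It divides both $M$ and $\binom{n-t}{k-t}$.

By taking unions of classes in (F3), we see that for fixed $t,k$ and large $n$, designs exist for all admissible $\lambda\le\binom{n-t}{k-t}$. After enlarging $C$, we may therefore assume that $k$ is large in terms of $t$. Take $\kappa=k$.

**Index $\lambda_0$.** Let $J$ be the complete $t$-graph on the $n$ points. Choose $1\le a\le t!M$ with $a\equiv n-t+1\pmod{t!M}$. The identity
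$$(n-t+1)\binom{n-i}{t-1-i}=(t-i)\binom{n-i}{t-i}$$
shows that the parameters $(t-1)$-$(n,t,a)$ are admissible. By the preceding paragraph, such a design $R$ exists. For $i<t$, the number of edges of $J\setminus R$ through an $i$-set is
$$\frac{n-t+1-a}{t-i}\binom{n-i}{t-1-i}.$$
This is a multiple of $M$, so $J\setminus R$ is divisible.

Take $\lambda_0-1$ copies of every edge of $R$. This family is $n^{-1/2}$-sparse. Extend each copy to a $k$-set at random, never making the same edge fresh twice. By Lemma 8, with positive probability the fresh edges have degree $\lesssim\sqrt n$ throughout. On this event at least $n/2$ vertices are always available, so the process finishes.

Let $\mathcal D$ be the resulting family and $\Sigma$ its graph of fresh edges. The blocks of $\mathcal D$ are distinct, since two equal blocks would share a fresh edge. We have
$$\lambda_0J=\partial\mathcal D+(\lambda_0-1)(J\setminus R)+(J\setminus\Sigma).$$
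Hence $J\setminus\Sigma$ is divisible too.

Decompose the last $\lambda_0$ graphs in this sum one after another by Theorem 2. For each, use the complex of sets whose $t$-subsets are all edges of that graph and which share at most $t$ points with every earlier block. Every $t$-set lies in at most $\lambda_0$ earlier blocks, so this complex is $k^{O(1)}n^{-1/2}$-dense. We obtain a $t$-$(n,k,\lambda_0)$ design with distinct blocks. It has at most $n^{t+1}$ blocks.

**All indices.** Let $\beta$ be the required number of blocks, and let $c$ be as in (F4). By taking complements within the family of all $k$-sets, we may assume that $\beta\le\frac12\binom nk$. If $\beta\ge n^c$, apply (F4).

Otherwise, add randomly permuted copies of the design of index $\lambda_0$ one at a time. The expected number of blocks that a new copy shares with the earlier copies is at most $n^{c+t+1}/\binom nk$. This is less than $1$, because $\binom nk\ge n^{k/2}$ and $k$ is large. So each copy can be chosen disjoint from the earlier ones. The union of $\lambda/\lambda_0$ copies is the required design. ∎

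## References

[B] J. L. Blanchard, A construction for Steiner 3-designs, *J. Combin. Theory Ser. A* 71 (1995).

[C] Y. Chang, A bound for Wilson's theorem (I)–(III), *J. Combin. Des.* 3–4 (1995–96).

[DP] M. Delcourt and L. Postle, Refined absorption: a new proof of the existence conjecture, arXiv:2402.17855.

[GJ] J. E. Graver and W. B. Jurkat, The module structure of integral designs, *J. Combin. Theory Ser. A* 15 (1973).

[GKLO] S. Glock, D. Kühn, A. Lo and D. Osthus, The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$, *Mem. Amer. Math. Soc.* 284 (2023).

[I] A. E. Ingham, On the difference between consecutive primes, *Quart. J. Math.* 8 (1937).

[K1] P. Keevash, The existence of designs, arXiv:1401.3665.

[K2] P. Keevash, The existence of designs II, arXiv:1802.05900.

[K3] P. Keevash, A short proof of the existence of designs, arXiv:2411.18291.

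[KLP] G. Kuperberg, S. Lovett and R. Peled, Probabilistic existence of regular combinatorial structures, *Geom. Funct. Anal.* 27 (2017); arXiv:1302.4295.

[LRV] S. Lovett, S. Rao and A. Vardy, Probabilistic existence of large sets of designs, arXiv preprint (2017).

[W1] R. M. Wilson, The necessary conditions for $t$-designs are sufficient for something, *Utilitas Math.* 4 (1973).

[W2] R. M. Wilson, An existence theory for pairwise balanced designs III, *J. Combin. Theory Ser. A* 18 (1975).
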